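\documentclass[onecolumn]{IEEEtran}
\usepackage{amsfonts,amsmath,amssymb,amsthm,bm}
\usepackage[noadjust]{cite}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{Rank}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{On List Decoding Reed-Solomon Codes up to Capacity in Near-Linear Time and in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

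\begin{abstract}
List decoding of ordinary Reed-Solomon codes is studied. For every $\eps>0$ and every prime $p$, explicit evaluation points are given, in a field of characteristic $p$ and of size polynomial in the length $n$, for which the code of any rate $R$ can be list decoded from a fraction $1-R-\eps$ of adversarial errors. For fixed $\eps$ and $p$, the decoder is deterministic and runs in time $n\polylog n$. The known decoders that reach capacity on Reed-Solomon codes require a characteristic larger than the dimension, and the exponent of their running time depends on $\eps$. The evaluation points are assembled from a constant number of field generators, shared according to a set system. Discarding the symbols that share a generator leaves a symmetry of the remaining points. We use these symmetries to reduce the problem to decoding a short vector of polynomials of very low rate, for which we give a new algorithm.
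\end{abstract}

\section{Introduction}

\IEEEPARstart{R}{eed-Solomon} (RS) codes protect data in many storage and communication systems, usually over fields of characteristic two. An RS code of rate $R$ corrects a fraction $(1-R)/2$ of errors uniquely. When the decoder may return a short list, the limit for any code is a fraction $1-R$, known as the list-decoding capacity. The algorithms of Sudan \cite{Sud} and of Guruswami and Sudan \cite{GS} reach the Johnson radius $1-\sqrt R$ on every RS code, and they can be implemented in near-linear time \cite{Ale}.

Three lines of work have gone past this radius. The first changes the code. Folded RS codes and multiplicity codes are efficiently decodable up to capacity \cite{GR,GW}, even in near-linear time \cite{GHKS}. Suitable subcodes of RS codes evaluated on a subfield are efficiently decodable up to capacity as well \cite{GX}. The second keeps the code and chooses its evaluation points. Random points give short lists up to capacity \cite{BGM,GZ,AGL}, though these results supply no decoder, and deterministic choices that pass the Johnson radius are studied in \cite{CGG}. The survey \cite{KR} names the problem of finding explicit points, together with an efficient decoder, as a major open problem.

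The third line is very recent. Brakensiek, Chen, Putterman, Zhang, and Zheng \cite{BCP} decode RS codes over prime fields up to capacity, for arbitrary evaluation points; see also \cite{Jer}. As presented in \cite{HKS}, the method needs a characteristic larger than the dimension of the code. At distance $\eps$ from capacity its running time is $q^{O_\eps(1)}$, where $q$ is the field size. It cannot extend to all RS codes over binary extension fields, since some of these have lists of superpolynomial size \cite{BKR,Zhu}. To the best of our knowledge, two questions were therefore open, even for non-explicit codes. Can any family of constant-rate RS codes of fixed characteristic be decoded up to capacity in polynomial time? Can any such family, in any characteristic, be decoded up to capacity in near-linear time?

In this paper we answer both questions affirmatively. For every $\eps>0$, every prime $p$, and every large enough $n$, we give $n$ explicit points in a field of characteristic $p$ and size $(pn)^{O_\eps(1)}$. For every $k$, the resulting $[n,k]$ RS code is list decodable from $n-k-\eps n$ errors, deterministically, in time $n\cdot\poly(2^{1/\eps^4},p,\log n)$ (Corollary~\ref{cor_main}). The code is neither folded nor restricted to a subcode.

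Our construction resembles a design of Cai and Schwartz \cite{CS}, which they developed for locally repairable codes. Their repair sets draw evaluation points from a small common pool according to a packing, and this lets the length outgrow the pool. They then gather all the symbols that use the same point into a column, whose erasure costs the decoder only one evaluation. We use a pool of \emph{field generators}. A pool of constant size serves every length, which keeps the field size polynomial. Here a column consists of the symbols that use the same generator. Our decoder erases a few columns on purpose, and in return for each it obtains an automorphism of the field that fixes all the remaining points.

Several other ingredients have precedents. Evaluation points of distinct prime degrees were used for the repair of RS codes in \cite{TYB}, and groups of points of the same prime degree in \cite{ZFF}. Linear interpolation through the conjugates of the received word is due to Guruswami and Xing \cite{GX}, following \cite{GW}. Such interpolation alone can leave exponentially many candidates. We remove them with the algorithm of Section~\ref{sec_vec}, which extends Sudan's to vectors of polynomials whose values are known only modulo a subspace.

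We proceed as follows. Section~\ref{sec_prel} collects notation and known facts. Section~\ref{sec_points} constructs the evaluation points. Section~\ref{sec_vec} treats vectors of polynomials, and Section~\ref{sec_dec} presents the list decoder and its parameters. Section~\ref{sec_conc} lists some open questions. The running time is analyzed in the appendix.

\section{Preliminaries}\label{sec_prel}

We fix the following notation.
\begin{itemize}
\item $[n]$ stands for $\{1,2,\dots,n\}$.
\item $F=\F_{q_0}$ is a field of characteristic $p$, and $K=\F_q$, with $q=q_0^M$, is an extension of it. The Galois group $\Gamma$ of $K/F$ is generated by $\phi:z\mapsto z^{q_0}$. The elements of a $\Gamma$-orbit are called \emph{conjugates}.
\item Automorphisms act on polynomials through their coefficients, and on vectors entry by entry.
\item The degree of a vector or a matrix of polynomials is the largest degree of an entry, and $\bm a\cdot\bm b=\sum_l a_lb_l$.
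\item We fix a basis $\bm\eta=(\eta_1,\dots,\eta_M)$ of $K$ over $F$. It identifies $K(x)$ with $F(x)^M$, and $K[x]$ with $F[x]^M$, preserving degrees.
\end{itemize}
We shall often use the identity
\begin{equation}\label{eqn_conj}
(\sigma f)(\sigma\alpha)=\sigma(f(\alpha))\qquad\text{for }f\in K[x],\ \alpha\in K,\ \sigma\in\Gamma.
\end{equation}

\subsection{Reed-Solomon Codes and Set Systems}

Let $\bm\alpha=(\alpha_1,\dots,\alpha_n)$ consist of distinct elements of $K$. The $[n,k]$ RS code on $\bm\alpha$ is the set of vectors $(f(\alpha_1),\dots,f(\alpha_n))$ with $f\in K[x]$ and $\deg f<k$. For $\bm y\in K^n$ define
\[
\cL(\bm y,t)=\{f\in K[x]~:~\deg f<k,\text{ and }f(\alpha_i)=y_i\text{ for at least $t$ indices }i\}.
\]
List decoding from $n-t$ errors means computing $\cL(\bm y,t)$.

A $(w,b,1)$-\emph{packing} is a family of $b$-subsets of $[w]$, called blocks, any two of which share at most one element. It is $\omega$-\emph{regular} if every element lies in exactly $\omega$ blocks. For a prime $b$, the $b^2+b$ lines of $\F_b^2$ form a $(b+1)$-regular $(b^2,b,1)$-packing.

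\subsection{Polynomial Matrices}

\begin{lemma}[\cite{For}]\label{lem_min}
Let $E$ be a field, and let $\cS\subseteq E(x)^\nu$ be an $E(x)$-subspace of dimension $\rho$. Then $\cS$ is spanned by the columns $\bm g_1,\dots,\bm g_\rho$ of a matrix $G\in E[x]^{\nu\times\rho}$, called a \emph{minimal basis}, with the following properties.
\begin{itemize}
\item[(I)] $G(\xi)$ has rank $\rho$ for every $\xi\in E$.
\item[(II)] Every polynomial vector in $\cS$ equals $G\bm\psi$ for some $\bm\psi\in E[x]^\rho$, and $\deg(G\bm\psi)=\max_l(\deg\psi_l+\deg\bm g_l)$.
\end{itemize}
\end{lemma}

By (II), the columns of $G$ of degree at most $\delta$ form a minimal basis of the span of all the polynomial vectors in $\cS$ of degree at most $\delta$. We call the passage from $\cS$ to this span \emph{trimming to degree $\delta$}.

\begin{lemma}\label{lem_corank}
If $B$ is a nonsingular square matrix over $K[x]$, then $\sum_{\xi\in K}\dim\ker B(\xi)\leq\deg\det B$.
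\end{lemma}
\begin{IEEEproof}
If $\dim\ker B(\xi)=z$, then after invertible column operations over $K$, there are $z$ columns divisible by $x-\xi$. Hence $(x-\xi)^z$ divides $\det B$.
\end{IEEEproof}

\section{Evaluation Points from Set Systems}\label{sec_points}

The decoder needs only two properties of the evaluation points.

\begin{definition}\label{def_adm}
A vector $\bm\alpha\in K^n$ is $(u,m)$-\emph{admissible} if the following hold.
\begin{itemize}
\item[(I)] The group $\Gamma$ has generators $\tau_1,\dots,\tau_w$ such that every \emph{column} $\{i\in[n]:\tau_c\alpha_i\neq\alpha_i\}$, $c\in[w]$, has size at most $u$.
\item[(II)] Every $\alpha_i$ has at least $m$ conjugates, and $\alpha_i$ is not conjugate to $\alpha_{i'}$ for $i\neq i'$.
\end{itemize}
\end{definition}

We want $u/n$ to be small and $m$ to be large. Points of $F$ have $u=0$ but $m=1$, while points that each generate $K$ have $m=M$ but $u=n$. Sharing a few generators among many points achieves both goals.

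\begin{construction}\label{cons_points}
Let $m_1,\dots,m_w$ be distinct primes, all different from $p$, and set $M=\prod_{c\in[w]}m_c$. For each $c\in[w]$ choose $\theta_c\in\F_{q_0^{m_c}}\setminus F$. Let $\cA$ be a family of $\ell$ distinct subsets of $[w]$, let $n\leq\ell q_0$, and let $D\subseteq F$ have size $\lceil n/\ell\rceil$. The evaluation points are any $n$ of the elements
\[
\alpha_{A,\beta}=\beta+\sum_{c\in A}\theta_c,\qquad A\in\cA,\ \beta\in D.
\]
\end{construction}

\begin{lemma}\label{lem_adm}
If every $c\in[w]$ lies in at most $\omega$ members of $\cA$, then the points of Construction~\ref{cons_points} are $(u,m)$-admissible with
\[
u=\omega\left\lceil\frac n\ell\right\rceil\qquad\text{and}\qquad m=\min_{A\in\cA}\prod_{c\in A}m_c.
\]
\end{lemma}
\begin{IEEEproof}
Put $\tau_c=\phi^{M/m_c}$. The exponents $M/m_c$ have greatest common divisor $1$, so the $\tau_c$ generate $\Gamma$. The automorphism $\tau_c$ fixes $F(\theta_{c'})$ pointwise for $c'\neq c$, and it generates the Galois group of $F(\theta_c)/F$. Thus it moves $\alpha_{A,\beta}$ only if $c\in A$, which proves (I).

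Suppose that $\sigma\alpha_{A,\beta}=\alpha_{A',\beta'}$ for some $\sigma\in\Gamma$. Writing $1_A$ for the indicator function of $A$, define
\[
\delta_c=1_A(c)\,\sigma\theta_c-1_{A'}(c)\,\theta_c\in F(\theta_c).
\]
Then $\sum_c\delta_c=\beta'-\beta$. Since $\tau_c$ fixes the right-hand side and every $\delta_{c'}$ with $c'\neq c$, it fixes $\delta_c$ too. Hence $\delta_c\in F$. This is impossible if $c$ lies in exactly one of $A$ and $A'$, so $A=A'$.

For $c\in A$, the trace of $\delta_c=\sigma\theta_c-\theta_c$ from $F(\theta_c)$ to $F$ equals both $0$ and $m_c\delta_c$. As $m_c\neq p$, we get $\delta_c=0$. Therefore $\beta=\beta'$, and $\sigma$ fixes the field $F(\theta_c:c\in A)$, whose degree is $\prod_{c\in A}m_c$. Both parts of (II) follow.
\end{IEEEproof}

The next lemma says how many columns must be erased to obtain independent conjugates. The number does not depend on $w$ or $M$.

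\begin{lemma}\label{lem_columns}
Let $\bm\alpha$ be $(u,m)$-admissible, and let the entries of $\bm h\in K[x]^r$ be linearly independent over $F(x)$. For every $e\in[r]$ there are $\sigma_1,\dots,\sigma_e\in\Gamma$ and $I\subseteq[n]$, with $|I|\geq n-(e-1)u$, such that
\begin{itemize}
\item[(I)] $\sigma_l\alpha_i=\alpha_i$ for all $l\in[e]$ and $i\in I$; and
\item[(II)] $\sigma_1\bm h,\dots,\sigma_e\bm h$ are linearly independent over $K(x)$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
For $J\subseteq[w]$, let $\Gamma_J$ be the group generated by $\{\tau_c:c\in J\}$, and let $\Lambda_J$ be the $K(x)$-span of $\{\sigma\bm h:\sigma\in\Gamma_J\}$. Write $\bm h=\bm\eta P$, where $P\in F[x]^{M\times r}$ has rank $r$. Then $\sigma\bm h=(\sigma\bm\eta)P$, and the vectors $\sigma\bm\eta$, $\sigma\in\Gamma$, form a basis of $K^M$. Hence $\dim\Lambda_{[w]}=r$.

Note that $\tau_c$ maps $\Lambda_{J\cup\{c\}}$ to itself. If $\Lambda_{J\cup\{c\}}=\Lambda_J$ for all $c\in[w]$, then $\Lambda_J$ is invariant under $\Gamma$ and contains $\bm h$, so $\Lambda_J=\Lambda_{[w]}$. Consequently, as long as $\dim\Lambda_J<r$, adding some element to $J$ increases the dimension. Since $\dim\Lambda_\varnothing=1$, we reach $\dim\Lambda_J\geq e$ with $|J|\leq e-1$. Choose $\sigma_1,\dots,\sigma_e\in\Gamma_J$ satisfying (II), and let $I$ be the complement of the columns indexed by $J$.
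\end{IEEEproof}

\section{Vectors of Polynomials under Affine Constraints}\label{sec_vec}

In this section we consider an unknown vector of polynomials of very low degree. At each point we are given an affine subspace, which may or may not contain its value. We show how to confine one linear function of the vector to a short list.

\begin{theorem}\label{thm_vec}
Let $1\leq r\leq s$ and $d\geq1$ be integers, and put $\gamma=32^s$. Let $\xi_1,\dots,\xi_N\in K$ be distinct, and let $H_j=\bm z_j+Z_j$, $j\in[N]$, be affine subspaces of $K^r$. Assume that $\kappa$ and $T$ satisfy
\begin{equation}\label{eqn_vec}
\sum_{j\in[N]}\dim Z_j\leq\kappa r\qquad\text{and}\qquad T>\kappa+\frac Ns+\gamma^rd.
\end{equation}
Call $\bm v\in K[x]^r$ \emph{consistent} if $\deg\bm v\leq d$ and $\bm v(\xi_j)\in H_j$ for at least $T$ indices $j$. Then one can compute a nonzero $\bm\lambda\in K[x]^r$ and a set $\cG\subseteq K[x]$, with $|\cG|\leq s$, such that $\bm\lambda\cdot\bm v\in\cG$ for every consistent $\bm v$.
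\end{theorem}

\begin{remark}
For $r=1$, every $H_j$ is either a point or an erasure, and the theorem follows from Sudan's algorithm. For $r>1$, it may happen that no $H_j$ is a point. We then alternate interpolation with trimming, which keeps all degrees proportional to $d$. When we cannot interpolate, we find a projection to fewer variables that still satisfies \eqref{eqn_vec}. This dichotomy is in the spirit of the Harder-Narasimhan filtrations used by Faltings and W\"ustholz \cite{FW}, but no result from there is needed.
\end{remark}

\begin{IEEEproof}
We use induction on $r$. Consider the monomials of degree at most $s$ in $Y_1,\dots,Y_r$. Their number is $\nu=\binom{r+s}{r}\leq4^s$, so
\begin{equation}\label{eqn_gamma}
\nu s+1\leq\gamma\qquad\text{and}\qquad r\nu^2+s\leq\gamma.
\end{equation}
Let $\Phi(\bm v)$ be the column vector of the values of these monomials at $\bm v$. It has degree at most $sd$ when $\bm v$ is consistent.

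A \emph{cover} is a minimal basis $G\in K[x]^{\nu\times\rho}$, of degree at most $sd$, whose column span contains $\Phi(\bm v)$ for every consistent $\bm v$. Its row indexed by a monomial $\mu$ is denoted by $G^{\mu}$. The identity matrix is a cover. Given a cover, we shall either finish or find a cover with fewer columns, so at most $\nu+1$ rounds are needed.

\emph{Step 1: A small cover.} Suppose that $\rho\leq s$. The $s+1$ rows indexed by $1,Y_1,\dots,Y_1^s$ satisfy a nontrivial linear relation, with coefficients $R_0,\dots,R_s\in K[x]$. Every consistent $\bm v$ then satisfies $\sum_lR_lv_1^l=0$. We return $\bm\lambda=(1,0,\dots,0)$ and the set $\cG$ of roots in $K[x]$ of $\sum_lR_lY^l$. From now on, assume that $\rho>s$.

\emph{Step 2: Relations among the rows.} List the monomials of degree less than $s$ as $\mu_1=1,\mu_2,\dots,\mu_{\nu'}$, in order of nondecreasing degree. Define
\[
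P_0=\{1\},\qquad P_a=P_{a-1}\cup\{\mu_aY_1,\dots,\mu_aY_r\}\quad\text{for }a\in[\nu'].
\]
Then $\mu_a\in P_{a-1}$, and $P_{\nu'}$ contains all $\nu$ monomials. Let $G[P_a]$ consist of the rows of $G$ indexed by $P_a$, and let $G_a$ be the $r\times\rho$ matrix whose rows are indexed by $\mu_aY_1,\dots,\mu_aY_r$. Set
\[
e_a=\rank G[P_a]-\rank G[P_{a-1}],
\]
so that $0\leq e_a\leq r$ and $\sum_ae_a\leq\rho$.

Take a basis among the rows of $G[P_{a-1}]$, and extend it by $e_a$ rows of $G_a$ to a basis of the row space of $G[P_a]$. By Cramer's rule, a nonzero multiple of each of the other $r-e_a$ rows of $G_a$ is a combination of these basis rows. All the coefficients involved may be taken to be polynomials of degree at most $\nu sd$. Collecting these relations gives polynomial matrices $U_a$ and $U'_a$ such that
\begin{equation}\label{eqn_U}
U_aG_a=U'_a\,G[P_{a-1}],
\end{equation}
where $U_a$ has size $(r-e_a)\times r$, rank $r-e_a$, and degree at most $\nu sd$.

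\emph{Step 3: Projection.} Suppose that some $a$ with $0<e_a<r$ satisfies
\begin{equation}\label{eqn_proj}
\sum_{j\in[N]}\dim\big(U_a(\xi_j)Z_j\big)\leq\kappa(r-e_a).
\end{equation}
Consider the instance with $r'=r-e_a$, $d'=\gamma d$, and $H'_j=U_a(\xi_j)H_j$, and with the same $\kappa$ and $T$. It satisfies \eqref{eqn_vec}, because $\gamma^{r'}d'\leq\gamma^rd$. If $\bm v$ is consistent, then by \eqref{eqn_gamma} the vector $U_a\bm v$ is consistent for the new instance. The induction hypothesis yields $\bm\lambda'$ and $\cG$. We return the same $\cG$ and $\bm\lambda=\bm\lambda'U_a$, which is nonzero since $U_a$ has full row rank. This step never applies when $r=1$.

\emph{Step 4: Interpolation.} Suppose that Step 3 does not apply. We claim that for every $a\in[\nu']$,
\begin{equation}\label{eqn_block}
\sum_{j\in[N]}\dim\big(Z_j\cap\ker U_a(\xi_j)\big)\leq\kappa e_a+r\nu sd.
\end{equation}
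If $e_a=r$, this follows from \eqref{eqn_vec}. If $e_a=0$, then $U_a$ is square and nonsingular, and Lemma~\ref{lem_corank} applies. Otherwise, the $j$th term equals $\dim Z_j-\dim(U_a(\xi_j)Z_j)$. Since \eqref{eqn_proj} fails, the sum is less than $\kappa r-\kappa(r-e_a)=\kappa e_a$.

For $j\in[N]$, define a subspace of $K^\rho$ by
\[
E_j=\big\{\bm\psi\in K^\rho~:~G_a(\xi_j)\bm\psi-\big(G^{\mu_a}(\xi_j)\bm\psi\big)\bm z_j\in Z_j\text{ for all }a\in[\nu']\big\},
\]
and let $E_{j,a}=\{\bm\psi\in E_j:G[P_a](\xi_j)\bm\psi=\bm0\}$ for $0\leq a\leq\nu'$. Then $E_{j,0}$ has codimension at most $1$ in $E_j$, and $E_{j,\nu'}=\{\bm0\}$ by Lemma~\ref{lem_min}-(I).

Now take $\bm\psi\in E_{j,a-1}$. Since $\mu_a\in P_{a-1}$, we have $G^{\mu_a}(\xi_j)\bm\psi=0$, and hence $G_a(\xi_j)\bm\psi\in Z_j$. By \eqref{eqn_U}, also $G_a(\xi_j)\bm\psi\in\ker U_a(\xi_j)$. Thus $\bm\psi\mapsto G_a(\xi_j)\bm\psi$ embeds $E_{j,a-1}/E_{j,a}$ into $Z_j\cap\ker U_a(\xi_j)$. Summing over $a$ and $j$, and using \eqref{eqn_block}, we obtain
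\[
\sum_{j\in[N]}\dim E_j\leq N+\kappa\rho+r\nu^2sd.
\]

Requiring a vector $\bm Q\in K[x]^\rho$ to have $\bm Q(\xi_j)$ orthogonal to $E_j$, for all $j$, imposes $\sum_j\dim E_j$ homogeneous linear conditions. Hence there is a nonzero such $\bm Q$ with
\[
\deg\bm Q\leq\frac1\rho\sum_{j\in[N]}\dim E_j\leq\kappa+\frac Ns+r\nu^2d,
\]
where we used $\rho>s$.

Let $\bm v$ be consistent. By Lemma~\ref{lem_min}-(II), $\Phi(\bm v)=G\bm\psi$ for some $\bm\psi\in K[x]^\rho$ of degree at most $sd$. In particular, $G^{\mu_a}\bm\psi=\mu_a(\bm v)$ and $G_a\bm\psi=\mu_a(\bm v)\,\bm v$. So $\bm\psi(\xi_j)\in E_j$ whenever $\bm v(\xi_j)\in H_j$, and the polynomial $\bm Q\cdot\bm\psi$ has at least $T$ roots. By \eqref{eqn_vec} and \eqref{eqn_gamma},
\[
\deg(\bm Q\cdot\bm\psi)\leq\kappa+\frac Ns+(r\nu^2+s)d<T,
\]
and therefore $\bm Q\cdot\bm\psi=0$. It follows that the space $\{G\bm\psi:\bm\psi\in K(x)^\rho,\ \bm Q\cdot\bm\psi=0\}$, which has dimension $\rho-1$, contains $\Phi(\bm v)$ for every consistent $\bm v$. Trimming it to degree $sd$ gives a cover with fewer than $\rho$ columns.
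\end{IEEEproof}

\section{List Decoding up to Capacity}\label{sec_dec}

Throughout this section $\bm\alpha$ is $(u,m)$-admissible, $\bm y\in K^n$ is the received word, and the integers $k\geq1$, $s\geq2$, and $t\leq n$ satisfy
\begin{equation}\label{eqn_main}
t>k+su+\frac ns+32^{s^2}\,\frac km.
\end{equation}

\subsection{The Decoder}

The decoder stores sets of candidates in the following form.

\begin{definition}\label{def_frame}
A \emph{frame} of rank $r$ is a pair $(f_0,\bm h)$, where $f_0\in K[x]$ and $\bm h=(h_1,\dots,h_r)\in K[x]^r$ have degree less than $k$, and $h_1,\dots,h_r$ form a minimal basis of an $F(x)$-subspace $\cV\subseteq K(x)=F(x)^M$. Its \emph{members} are the polynomials of degree less than $k$ in $f_0+\cV$.
\end{definition}

By Lemma~\ref{lem_min}-(II), every member can be written uniquely as
\begin{equation}\label{eqn_coord}
f=f_0+\bm h\cdot\bm v,\qquad\bm v\in F[x]^r,\quad\deg\bm v<k.
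\end{equation}
We call $\bm v$ the \emph{coordinate vector} of $f$. Its coefficients lie in $F$, so it is fixed by $\Gamma$.

\begin{lemma}\label{lem_restrict}
Given a frame of rank $r\geq1$, a nonzero $\bm\lambda\in K[x]^r$, and $g\in K[x]$, consider the members whose coordinate vectors satisfy $\bm\lambda\cdot\bm v=g$. Either there are none, or they are exactly the members of a frame of rank less than $r$.
\end{lemma}
\begin{IEEEproof}
Let $f'_0$ be one such member, and put $\cV'=\{\bm h\cdot\bm v:\bm v\in F(x)^r,\ \bm\lambda\cdot\bm v=0\}$. This space has dimension less than $r$, because $\bm\lambda\neq\bm0$. The members in question are the polynomials of degree less than $k$ in $f'_0+\cV'$. Trimming $\cV'$ to degree $k-1$ gives the required frame.
\end{IEEEproof}

We supply the equations for Lemma~\ref{lem_restrict} in two ways, depending on the rank. The first uses the interpolation of \cite{GX}, after erasing a few columns.

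\begin{lemma}\label{lem_large}
Given a frame of rank $r\geq s$, one can compute a nonzero $\bm\lambda\in K[x]^r$ and $g\in K[x]$ such that $\bm\lambda\cdot\bm v=g$ for the coordinate vector of every member that lies in $\cL(\bm y,t)$.
\end{lemma}
\begin{IEEEproof}
Apply Lemma~\ref{lem_columns} with $e=s$ to get $\sigma_1,\dots,\sigma_s$ and $I$. Counting unknowns, there are $Q_0,\dots,Q_s\in K[x]$ of degree at most $n/s$, not all zero, such that
\[
Q_0(\alpha_i)+\sum_{l\in[s]}Q_l(\alpha_i)\,\sigma_l(y_i)=0\qquad\text{for all }i\in I.
\]
By \eqref{eqn_main}, $|I|\geq t-su>n/s$. Hence $Q_1,\dots,Q_s$ are not all zero, since otherwise $Q_0$ would have too many roots.

Let $f\in\cL(\bm y,t)$. If $i\in I$ and $f(\alpha_i)=y_i$, then $(\sigma_lf)(\alpha_i)=\sigma_l(y_i)$ by \eqref{eqn_conj}. Thus $Q_0+\sum_lQ_l\,\sigma_lf$ has at least $t-su$ roots. Its degree is less than $k+n/s$, so it is zero by \eqref{eqn_main}. If $f$ is a member, substituting \eqref{eqn_coord} gives $\bm\lambda\cdot\bm v=g$ with
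\[
\bm\lambda=\sum_{l\in[s]}Q_l\,\sigma_l\bm h\qquad\text{and}\qquad g=-Q_0-\sum_{l\in[s]}Q_l\,\sigma_lf_0.
\]
Finally, $\bm\lambda\neq\bm0$ by Lemma~\ref{lem_columns}-(II).
\end{IEEEproof}

A frame of small positive rank may still have exponentially many members. However, its coordinate vectors are short and defined over $F$. Each received symbol therefore constrains them at $m$ conjugate points, while their degree stays below $k$.

\begin{lemma}\label{lem_small}
Given a frame of rank $1\leq r<s$, one can compute a nonzero $\bm\lambda\in K[x]^r$ and a set $\cG\subseteq K[x]$, with $|\cG|\leq s$, such that $\bm\lambda\cdot\bm v\in\cG$ for the coordinate vector of every member that lies in $\cL(\bm y,t)$.
\end{lemma}
\begin{IEEEproof}
Apply Lemma~\ref{lem_columns} with $e=r$. Let $B$ be the nonsingular $r\times r$ matrix with rows $\sigma_1\bm h,\dots,\sigma_r\bm h$. For $i\in I$ define
\[
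H_i=\Big\{\bm z\in K^r~:~B(\alpha_i)\bm z=\big(\sigma_l(y_i-f_0(\alpha_i))\big)_{l\in[r]}\Big\},
\]
and let $I'=\{i\in I:H_i\neq\varnothing\}$. By Lemma~\ref{lem_corank},
\begin{equation}\label{eqn_slope}
\sum_{i\in I'}\dim H_i\leq\deg\det B\leq rk.
\end{equation}

Let $f=f_0+\bm h\cdot\bm v$ be a member in $\cL(\bm y,t)$. There are at least $t-su$ indices $i\in I$ with $f(\alpha_i)=y_i$. For each of them, apply $\sigma_l$ to the equation $\bm h(\alpha_i)\cdot\bm v(\alpha_i)=y_i-f_0(\alpha_i)$. Since $\sigma_l$ fixes both $\alpha_i$ and $\bm v$, we get $\bm v(\alpha_i)\in H_i$. Then \eqref{eqn_conj} gives
\[
\bm v(\phi^j\alpha_i)\in\phi^j(H_i)\qquad\text{for }0\leq j<m.
\]

By Definition~\ref{def_adm}-(II), the $N=m|I'|\leq mn$ points $\phi^j\alpha_i$, with $i\in I'$ and $0\leq j<m$, are distinct. Each $\phi^j(H_i)$ is an affine subspace of the same dimension as $H_i$. We apply Theorem~\ref{thm_vec} to these points and subspaces, with
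\[
d=k,\qquad\kappa=mk,\qquad T=m(t-su).
\]
The first condition in \eqref{eqn_vec} follows from \eqref{eqn_slope}. The second follows on multiplying \eqref{eqn_main} by $m$. We have just seen that $\bm v$ is consistent, so the theorem provides $\bm\lambda$ and $\cG$.
\end{IEEEproof}

\begin{theorem}\label{thm_dec}
Let $\bm\alpha$ be $(u,m)$-admissible, with given generators $\tau_1,\dots,\tau_w$, and assume \eqref{eqn_main}. For every $\bm y\in K^n$, the list $\cL(\bm y,t)$ has at most $s^{s-1}$ elements, and it can be computed deterministically in time
\[
n\cdot\poly\big(2^{s^2},w,p,\log q\big).
\]
A Las Vegas algorithm achieves the same bound in expectation without the dependence on $p$.
\end{theorem}
\begin{IEEEproof}
We build a tree of frames. The root is $(0,\bm\eta)$, which has rank $M$ and whose members are all the polynomials of degree less than $k$. At a frame of rank at least $s$, we apply Lemma~\ref{lem_large} and then Lemma~\ref{lem_restrict}, creating at most one child. At a frame of rank between $1$ and $s-1$, we apply Lemma~\ref{lem_small} and then Lemma~\ref{lem_restrict} for every $g\in\cG$, creating at most $s$ children.

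If an element of $\cL(\bm y,t)$ is a member of a frame of positive rank, then it is a member of one of its children. Ranks decrease strictly, so it is eventually the only member $f_0$ of a frame of rank $0$. The tree has at most $s^{s-1}$ frames of rank $0$, and at most $M+s^s$ frames in total. We evaluate each of these polynomials $f_0$ and output those that agree with $\bm y$ in at least $t$ positions. The time bound is proved in the appendix.
\end{IEEEproof}

\subsection{Explicit Codes}

We now choose the set system. The simplest choice has one generator in each block.

\begin{corollary}\label{cor_main}
Let $0<\eps<1$ and $s=\lceil4/\eps\rceil$. For every prime $p$ and every $n\geq2s^2$, there are $n$ points in a field of characteristic $p$ and size
\[
q\leq(pn)^{2^{O(1/\eps^4)}}
\]
with the following property. For every $k\leq(1-\eps)n$, the $[n,k]$ RS code on these points can be list decoded from $n-k-\eps n$ errors, with at most $s^{s-1}$ codewords in the output. Both the construction and the decoder are deterministic and run in time $n\cdot\poly(2^{1/\eps^4},p,\log n)$.
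\end{corollary}
\begin{IEEEproof}
Let $q_0$ be the smallest power of $p$ that is at least $n$. In Construction~\ref{cons_points}, take $w=2s^2$, let $\cA$ consist of the singletons of $[w]$, and let $m_1,\dots,m_w$ be the smallest primes other than $p$ that are at least $m=s\cdot32^{s^2}$. By Bertrand's postulate, $M\leq(2^{w+1}m)^w=2^{O(s^4)}$.

By Lemma~\ref{lem_adm}, the points are $(u,m)$-admissible with $u=\lceil n/w\rceil\leq n/s^2$. The right-hand side of \eqref{eqn_main} is then at most $k+3n/s$, which is less than $k+\eps n$. Theorem~\ref{thm_dec} applies with $t=\lceil k+\eps n\rceil$.

The field $K$ can be constructed deterministically in time $\poly(p,\log q)$ \cite{Sho}. Bases of its subfields are found by linear algebra over $\F_p$, and they give $\theta_1,\dots,\theta_w$ and $D$.
\end{IEEEproof}

The primes in Corollary~\ref{cor_main} are exponential in $1/\eps^2$. With overlapping blocks, as in \cite{CS}, primes of size $\poly(1/\eps)$ suffice.

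\begin{corollary}\label{cor_packing}
Let $\eps$, $s$, and $q_0$ be as above, and let $b$ be a prime with $2s^2\leq b\leq4s^2$. Let $\cA$ be the packing formed by the lines of $\F_b^2$, and let $m_1,\dots,m_{b^2}$ be the first $b^2$ primes other than $p$. For $n\geq b^2+b$, the points of Construction~\ref{cons_points} satisfy the conclusion of Corollary~\ref{cor_main}, with $1/\eps^4$ replaced by $\eps^{-4}\log(2/\eps)$.
\end{corollary}
\begin{IEEEproof}
Lemma~\ref{lem_adm} gives $u=(b+1)\lceil n/(b^2+b)\rceil\leq2n/b\leq n/s^2$. Since $s\geq5$, we have $b\geq50$, and the product of the $b$ primes in a block is at least
\[
b!\geq(b/3)^b\geq16^{2s^2}\geq s\cdot32^{s^2}.
\]
Moreover, $\log M=O(b^2\log b)$. The rest of the proof is unchanged.
\end{IEEEproof}

Table~\ref{tab_comp} compares these codes with earlier results on RS codes that are neither folded nor restricted to a subcode.

\begin{table}[t]
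\caption{List decoding of Reed-Solomon codes of constant rate $R$, for fixed $\eps$ and $q=\poly(n)$}
\label{tab_comp}
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
Evaluation points & Characteristic & Error fraction & Time & Ref.\\
\hline\hline
arbitrary & any fixed & $1-\sqrt R-\eps$ & $n\polylog n$ & \cite{GS,Ale}\\
in a subfield & any & $1-R-\eps$ & exponential & \cite{GX}\\
random & any & $1-R-\eps$ & no decoder given & \cite{BGM,GZ,AGL}\\
arbitrary & $p>k$ & $1-R-\eps$ & $n^{O_\eps(1)}$ & \cite{BCP,Jer,HKS}\\
\hline
explicit & any fixed & $1-R-\eps$ & $n\polylog n$ & Cor.~\ref{cor_main}, \ref{cor_packing}\\
explicit & any & $1-R-\eps$ & $n\polylog n$ (Las Vegas) & Thm.~\ref{thm_dec}, Cor.~\ref{cor_main}\\
\hline
\end{tabular}
\end{table}

\begin{remark}
The results are asymptotic, and the constants are far too large for practical use. The decoders of \cite{BCP,Jer} remain stronger in two respects: they accept arbitrary evaluation points, and they work over fields of linear size. We have not tried to optimize the bound $s^{s-1}$ on the output size.
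\end{remark}

\section{Conclusion}\label{sec_conc}

We have shown that RS codes can be list decoded up to capacity in near-linear time, in every characteristic. The evaluation points share a constant number of field generators according to a set system. Erasing a few columns confines the message to a space of bounded dimension over $F(x)$. The conjugates of the evaluation points then turn the remaining search into a problem of very low rate, which is solved by Theorem~\ref{thm_vec}.

Several questions remain. Can the exponent of the field size be made polynomial in $1/\eps$, or even independent of $\eps$? Does the decoder extend to list recovery at capacity? Is near-linear time also possible over prime fields, where there are no automorphisms to use?

\appendix[Running Time]

We rely on the following known algorithms. Let $E$ be a finite field of characteristic $p$, and consider matrices over $E[x]$ with at most $\mu$ rows and columns and degree at most $\delta$. Each of (T1)--(T3) can be done deterministically in time $\delta\cdot\poly(\mu,\log\delta,\log|E|)$.
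\begin{itemize}
\item[(T1)] Computing products, ranks, minors, and a maximal independent set of rows; and evaluating at, or interpolating from, $\delta$ points \cite{GG}.
\item[(T2)] Computing a minimal basis of the kernel of a matrix \cite{ZLS}. Applied twice, this gives a minimal basis of a space described by a spanning set.
\item[(T3)] Computing a reduced basis of the $E[x]$-module generated by the columns of a matrix \cite{Ale}. A basis is reduced if it satisfies the degree formula in Lemma~\ref{lem_min}-(II).
\item[(T4)] Finding all roots in $E[x]$ of a nonzero polynomial in $E[x][Y]$ with $x$-degree at most $\delta$ and $Y$-degree at most $\mu$. This takes the same time, plus $\delta\cdot\poly(\mu)$ calls to a root finder for polynomials of degree at most $\mu$ over $E$ \cite{Ale,NRS}. Each call takes deterministic time $\poly(\mu,p,\log|E|)$, or expected time $\poly(\mu,\log|E|)$ \cite{Ber}.
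\end{itemize}
We check that every step of the decoder reduces to these tasks.

\emph{Interpolation.} In Step 4 of Theorem~\ref{thm_vec} and in Lemma~\ref{lem_large}, we need a nonzero polynomial vector $\bm Q$ of least degree with $W_j\bm Q(\xi_j)=\bm0$ for all $j\in[N]$. Here the $W_j$ are constant matrices, computed separately at each point and padded with zero rows to a common size. Interpolate a matrix $W$ of degree less than $N$ with $W(\xi_j)=W_j$, and put $\Pi=\prod_j(x-\xi_j)$. The solutions $\bm Q$ correspond bijectively to the polynomial vectors $(\bm Q,\bm Q')$ satisfying $W\bm Q=\Pi\bm Q'$. For nonzero solutions $\deg\bm Q'<\deg\bm Q$. So a column of least degree in a minimal basis of this kernel gives the required $\bm Q$, by (T2).

\emph{Lemma~\ref{lem_restrict}.} The equation $\bm\lambda\cdot\bm v=g$ is a system of $M$ equations over $F[x]$. Thus (T2) computes a minimal basis of $\cV'$, and trimming just deletes columns. To find $f'_0$, use (T2) to compute a minimal basis of the space
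\[
\{(z,\ zf_0+\bm h\cdot\bm v)~:~z\in F(x),\ \bm v\in F(x)^r,\ \bm\lambda\cdot\bm v=zg\}\subseteq F(x)^{1+M}.
\]
Multiply its first row by $x^{k-1}$, and reduce the resulting module by (T3). The wanted members are the polynomials $f$ for which $(x^{k-1},f)$ is a vector of degree $k-1$ in this module. By the degree formula, one exists if and only if some basis vector of degree at most $k-1$ has a nonzero first entry. That entry is a constant multiple of $x^{k-1}$, and rescaling the vector gives $f'_0$.

\emph{The other steps.} Lemma~\ref{lem_columns} is used with $e\leq s$, and needs $\poly(w,M,s)$ rank computations. Steps 1--3 of Theorem~\ref{thm_vec} use (T1), (T2), (T4), and linear algebra on constant matrices at each point. The final test of a candidate is one multipoint evaluation.

\emph{Sizes.} The tree has at most $M+s^s$ frames. Each call to Theorem~\ref{thm_vec} has fewer than $s$ levels of recursion, with at most $4^s+1$ rounds on each level, and each level multiplies $d$ by $32^s$. Every frame has degree less than $k$, so degrees do not accumulate along the tree. Since $m\leq M$, all matrices have $\poly(2^s,M)$ rows and columns, and both their degrees and the numbers of points are at most $n\cdot\poly(2^{s^2},M)$. Finally, $M$ and $\log_2n$ are at most $\log_2q$. This gives the bound in Theorem~\ref{thm_dec}. The characteristic enters only through the root finder in (T4), which proves the Las Vegas claim.

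\end{document}
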